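\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage{dsfont}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\1}{{\mathds 1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\Rz}{\mathcal R}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[The Riesz transform for $p>2$ and Lusin approximation]{The Riesz transform is bounded on $L^p$ for some $p>2$ exactly when Sobolev functions have Lusin approximations}
\author{Claude}
\date{Autonomous unpublished manuscript}


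\begin{abstract}
We characterize the complete Riemannian manifolds and the graphs on which the Riesz transform $\nabla\Delta^{-1/2}$ is bounded on $L^p$ for some $p>2$. They are those where, for some $q>2$, every $f\in W^{1,2}$ agrees outside a set of any prescribed measure $s$ with a function $g$ such that $\|\nabla g\|_q\le Cs^{1/q-1/2}\|\nabla f\|_2$. We assume no volume doubling, Poincar\'e inequality, curvature bound or heat kernel estimate. As a consequence, boundedness for some $p>2$ is invariant under bi-Lipschitz changes of metric, and under rough isometries between spaces of bounded geometry. In the same generality, we show that the critical exponent of the Riesz transform is determined by a decay estimate for the energy of harmonic functions.
\end{abstract}

\maketitle

\noindent{\bf Keywords:} Riesz transform, Lusin approximation, quasi-isometry, harmonic functions, obstacle problem, graphs, Riemannian manifolds.

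\tableofcontents

\section{Introduction}

Let $\Delta$ be the non-negative Laplacian of $\R^n$. The Riesz transform $\nabla\Delta^{-1/2}$ is a singular integral, and for this reason $\|\nabla f\|_p$ and $\|\Delta^{1/2}f\|_p$ are comparable for every $p\in(1,\infty)$. The two quantities still make sense when $\R^n$ is replaced by a complete Riemannian manifold or a weighted graph $(\Gamma,m)$, and they are equal when $p=2$. Write $\F$ for the space of the functions $f\in L^2$ with $\nabla f\in L^2$. Strichartz \cite{Str83} asked for which spaces and which exponents one has
\begin{equation}\label{Rp}\tag{R$_p$}
\|\nabla f\|_p\le C\|\Delta^{1/2}f\|_p\qquad\text{for } f\in\F,
\end{equation}
and the reverse inequality
\begin{equation}\label{RRp}\tag{RR$_p$}
\|\Delta^{1/2}f\|_p\le C\|\nabla f\|_p\qquad\text{for } f\in\F.
\end{equation}
Here is a summary of what is known.

\begin{enumerate}[(i)]
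\item The bound \eqref{Rp} always holds for $p\in(1,2]$. This was conjectured by Coulhon and Duong \cite{CD03} and recently proved by Chen, Jiang, Li and Li \cite{CJLL26}, who built on \cite{OSS26}. See \cite{Wan26} for graphs.

\item Under volume doubling and the $L^2$ Poincar\'e inequality, \eqref{Rp} holds for some $p>2$ \cite{AC05,BR09}. The exact range is then described by gradient estimates for the heat semigroup or for harmonic functions \cite{ACDH04,She05,CJKS20}. The Poincar\'e inequality is weakened in \cite{BF16,Jia21}, where doubling and Gaussian upper bounds are still required.

\item Sufficient conditions for $p>2$ that do not mention doubling are based on curvature \cite{Bak87,He26}, or on a pointwise commutation between the gradient and the semigroup \cite{CDLY26}.

\item On the connected sum $\R^n\#\R^n$, $n\ge3$, \eqref{Rp} holds if and only if $p<n$ \cite{CCH06}. It fails for all $p>2$ on $\R^2\#\R^2$ \cite{CD99} and on Vicsek graphs \cite{CCFR17}.

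\item The range of exponents is not stable. For each $p>2$, there is a uniformly elliptic operator on $\R^2$ for which \eqref{Rp} fails \cite{AT98}. The perturbation theorems of \cite{CDu07,JL20} preserve \eqref{Rp} under heat kernel assumptions, for metrics that are close at infinity.
\end{enumerate}

Feneuil \cite{Fen25} proposed slow diffusion as the general reason behind the Vicsek example. His main theorem asserts that doubling and a sub-Gaussian upper bound with walk dimension $\beta>2$ exclude \eqref{Rp} for all $p>2$.\footnote{The proof interpolates between Poincar\'e inequalities with different exponents \cite[Theorem 3.1]{Fen25}. We have not been able to justify this step in general, and we use no result of \cite{Fen25}.} He also conjectured that, on a doubling space, \eqref{Rp} for some $p>2$ forces a Gaussian upper bound. The underlying question is this: \emph{which geometric property is equivalent to the validity of \eqref{Rp} for some $p>2$?} In view of (v), it is not even clear that there is such a property, if ``geometric'' is to mean stable under quasi-isometry.

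\medskip

The goal of this article is to answer this question. Let $2\le p<q<\infty$. We say that $\Gamma$ has the \emph{Lusin property} \eqref{Lpq} if there exists $C>0$ such that, for every $f\in\F$ and every $s>0$, we can find $g\in\F$ with
\begin{equation}\label{Lpq}\tag{L$_{p,q}$}
m(\{f\ne g\})\le s\qquad\text{and}\qquad\|\nabla g\|_q\le C s^{\frac1q-\frac1p}\|\nabla f\|_p.
\end{equation}
This condition involves only the measure and the length of the gradient. In $\R^n$, it follows from the classical approximation of Sobolev functions by Lipschitz functions.

In all our statements, $\Gamma$ is a manifold or a graph as defined in Section~\ref{Sdef}. Manifolds are only required to be complete and connected. Graphs are connected and satisfy the local condition \eqref{kappa}.

\begin{theorem}\label{ThMain}
The following are equivalent:
\begin{enumerate}[i.]
\item \eqref{Rp} holds for some $p>2$;
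\item \eqref{Rp} and \eqref{RRp} hold for all $p$ in an open interval containing $2$;
\item {\rm(L$_{2,q}$)} holds for some $q>2$.
\end{enumerate}
\end{theorem}

Since (R$_2$) is always true, this is essentially the case $p=2$ of the next theorem, which tells when the range of exponents extends beyond a given $p$.

\begin{theorem}\label{ThOpen}
Let $2\le p<q<\infty$.
\begin{enumerate}[i.]
\item If {\rm(R$_q$)} holds, then \eqref{Rp} and \eqref{Lpq} hold.
\item If \eqref{Rp} and \eqref{Lpq} hold, then {\rm(R$_r$)} holds for some $r>p$.
\end{enumerate}
The exponent $r$ and the constants in the conclusions depend only on $p$, $q$, the constants in the hypotheses and, for graphs, the constant $\kappa$ in \eqref{kappa}.
\end{theorem}

The Lusin property is stable, and so we obtain:

\begin{theorem}\label{ThQI}
Assume that either
\begin{enumerate}[(a)]
\item $\Gamma$ and $\Gamma'$ are bi-Lipschitz equivalent, or
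\item $\Gamma$ and $\Gamma'$ have bounded geometry and are roughly isometric (one may be a graph and the other a manifold).
\end{enumerate}
Then \eqref{Lpq} holds on $\Gamma$ if and only if it holds on $\Gamma'$. In particular, \eqref{Rp} holds for some $p>2$ on $\Gamma$ if and only if it holds for some, possibly different, $p>2$ on $\Gamma'$.
\end{theorem}

For a finitely generated group, the validity of \eqref{Rp} for some $p>2$ is therefore independent of the generating set. It is a quasi-isometry invariant, and it is shared by all the regular covers of compact manifolds with this deck group. Likewise, \eqref{Rp} fails for all $p>2$ on every space of bounded geometry that is roughly isometric to a Vicsek graph or to $\R^2\#\R^2$.

\medskip

By (v), no stable condition can give the value of the critical exponent
\[
p_*:=\sup\{p\ge2\,:\,\text{\eqref{Rp} holds}\}.
\]
We show that harmonic functions give it. Let $\D$ be the space of the functions whose differential is an $L^2$ limit of differentials of compactly supported functions. For $p\in(2,\infty)$, we say that \eqref{Hp} holds if there exists $C>0$ with the following property. For every set $E$ of finite positive measure and every $K\ge1$, there is an open set $U$ with $m(U)\le Km(E)$ such that
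\begin{equation}\label{Hp}\tag{H$_p$}
\int_E|\nabla u|^2\,dm\le C K^{\frac2p-1}\int_\Gamma|\nabla u|^2\,dm\quad\text{for all $u\in\D$ harmonic in $U$.}
\end{equation}

\begin{theorem}\label{ThH}
Let $p\in(2,\infty)$. The Riesz transform is of restricted weak type $(p,p)$ if and only if \eqref{Hp} holds. Consequently \eqref{Rp} implies \eqref{Hp}, which implies {\rm(R$_r$)} for all $r\in(2,p)$. In other words, $p_*$ is the supremum of the exponents for which \eqref{Hp} holds, and $p_*=2$ if there is none.
\end{theorem}

This extends the reverse H\"older criteria of \cite{She05,AC05,CJKS20,Jia21} to arbitrary spaces. The pair $(E,U)$ takes the place of a ball and its dilate.

The criteria can be checked in practice, as the following consequences show.

\begin{corollary}\label{Cor}
\begin{enumerate}[i.]
\item Assume that for every $f\in\F$ there is a function $G\ge0$ such that $\|G\|_{L^{2,\infty}}\le C\|\nabla f\|_2$ and
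\begin{equation}\label{Haj}
|f(x)-f(y)|\le\dist(x,y)\big(G(x)+G(y)\big)
\end{equation}
for $x,y$ outside a null set. Then \eqref{Rp} holds for some $p>2$.

\item If $\Gamma$ has bounded geometry and is roughly isometric to the lamplighter group $\Z_2\wr\Z$, then $p_*>2$, and \eqref{Rp} holds if and only if $1<p<p_*$.

\item If $\Gamma$ is $\Lambda$-bi-Lipschitz equivalent to a manifold with non-negative Bakry--\'Emery Ricci curvature, then \eqref{Rp} holds for $2\le p\le2+\varepsilon$. Both $\varepsilon>0$ and the constant depend only on $\Lambda$, and not on the dimension.

\item Let $\Gamma$ be a non-compact doubling manifold and let $p>2$. Assume that
\begin{equation}\label{RH}
\Big(\fint_B|\nabla u|^p\,dm\Big)^{1/p}\le C\Big(\fint_{2B}|\nabla u|^2\,dm\Big)^{1/2}
\end{equation}
for every ball $B$ and every $u$ harmonic in $3B$. Then {\rm(R$_r$)} holds for $2<r<p$.
\end{enumerate}
\end{corollary}

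Item \textit{i.} contains the theorem of Auscher and Coulhon recalled in (ii). Indeed, under doubling and the $L^2$ Poincar\'e inequality, one can take $G=C(M|\nabla f|^2)^{1/2}$, where $M$ is the Hardy--Littlewood maximal operator \cite[Theorem 3.2]{HK00}. The spaces in \textit{ii.} have exponential growth and no spectral gap. Item \textit{iii.} applies to $-\mathrm{div}(a\nabla)$ on $\R^n$, where $a$ is real, symmetric, measurable and uniformly elliptic. Item \textit{iv.} assumes neither a Poincar\'e inequality nor a heat kernel bound.

\medskip

Let us describe the proofs and the ideas that they borrow. The main step is Theorem~\ref{ThOpen}~\textit{ii}. We truncate $f$ at $N$ different scales. If $b$ is one of the $N$ errors, then $\Delta^{1/2}b$ is controlled both in $L^1$, because $b$ has small support, and in $L^q$. These functions thus live at different scales, their average is small in $L^p$, and we can iterate. Averaging truncations is the device used by Keith and Zhong \cite{KZ08} to improve Poincar\'e inequalities on doubling spaces. Lipschitz truncation was used earlier for higher integrability by Lewis \cite{Lew93}, and for the reverse Riesz inequality in \cite{AC05}.

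The converse implications rest on the obstacle decomposition of \cite{OSS26,CJLL26}. We need a linear version, in which one exceptional set serves for a whole family of functions (Lemma~\ref{lemSweep}). In Theorem~\ref{ThH}, it is combined with a factorization argument of Nikishin--Maurey type \cite{Mau74}.

\medskip

\noindent{\bf Questions.} The following points are not addressed here.
\begin{enumerate}[A.]
\item Does the Lusin property imply the hypothesis of Corollary~\ref{Cor}~\textit{i.} on doubling spaces with Gaussian upper bounds?

\emph{Comment:} Theorem~\ref{ThOpen} provides approximations with a gradient in $L^q$, whereas \eqref{Haj} provides Lipschitz ones.

\item Is there a simple variant of \eqref{Hp} that is equivalent to the strong bound \eqref{Rp}?

\emph{Comment:} This only matters at $p=p_*$. If $p_*<\infty$ and (L$_{p_*,q}$) holds for some $q>p_*$, then (R$_{p_*}$) fails by Theorem~\ref{ThOpen}.
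\end{enumerate}

\medskip

\noindent{\bf Notation.} All functions are real-valued. The relation $X\lesssim Y$ stands for $X\le CY$, with $C$ independent of the functions, sets and scales under consideration, and $X\approx Y$ stands for $X\lesssim Y\lesssim X$. We write $p'$ for the conjugate exponent, $h^*$ for the decreasing rearrangement of $|h|$, and $f_B$ for the average of $f$ on $B$.

\section{Definitions in graphs and Riemannian manifolds}\label{Sdef}

\subsection{Graphs}
A graph is a countable set $\Gamma$ with symmetric weights $\mu_{xy}\ge0$. We write $x\sim y$ if $\mu_{xy}>0$, and we assume that the graph is connected and locally finite. It carries the path distance $\dist$, the measure $m(x)=\sum_y\mu_{xy}$, and the Laplacian
\[
\Delta f(x)=\frac1{m(x)}\sum_y\mu_{xy}\big(f(x)-f(y)\big).
\]
The differential of $f$ at $x$ is the vector $df(x)=(f(y)-f(x))_{y\sim x}$, with the Euclidean norm
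\[
\nabla f(x):=|df(x)|=\Big(\frac1{2m(x)}\sum_y\mu_{xy}|f(y)-f(x)|^2\Big)^{1/2}.
\]
A $1$-form is a field of such vectors. We let $B(x,r)=\{y:\dist(x,y)\le r\}$ and $V(x,r)=m(B(x,r))$, and we always assume that
\begin{equation}\label{kappa}
\kappa:=\sup_{x\in\Gamma}\frac{V(x,1)}{m(x)}<\infty.
\end{equation}
This holds as soon as the transition probabilities $\mu_{xy}/m(x)$ are bounded below on the edges. Here $\F=L^2(\Gamma,m)$, every set is open, and test functions are the finitely supported functions.

The graph has \emph{bounded geometry} if its degrees are bounded and $\mu_{xy}\approx1$ on the edges.

\subsection{Riemannian manifolds}
A manifold is a complete connected Riemannian manifold without boundary, together with a measure $m$ with smooth positive density. We write $\dist$ for the distance, $V(x,r)=m(B(x,r))$, $df$ for the differential and $\nabla f=|df|$. We also allow the metric and the density to be merely measurable, provided that they are uniformly comparable to smooth ones as above.

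The test functions are those of $C_0^\infty(\Gamma)$. By completeness, they are dense in $\F=W^{1,2}(\Gamma)$. The Laplacian is the self-adjoint operator associated with the form $\|\nabla f\|_2^2$ on $\F$. We set $\kappa=1$.

The manifold has \emph{bounded geometry} if its metric is smooth, $m$ is the Riemannian measure, the Ricci curvature is bounded below, and $\inf_xV(x,1)>0$.

\subsection{Common notions}
In both settings, the gradient is local:
\begin{equation}\label{local}
m(\{\nabla b\neq0\})\le\kappa\,m(\{b\ne0\}).
\end{equation}
We put $A:=\Delta^{1/2}$. Its domain is $\F$, and $\|Af\|_2=\|\nabla f\|_2$. By subordination, the semigroup $e^{-tA}$ is positive and contractive on every $L^r$, $1\le r\le\infty$. So is $\eta(A+\eta)^{-1}$ for $\eta>0$, whence
\begin{equation}\label{resolvent}
\|Af\|_r\le2\|(A+\eta)f\|_r\qquad\text{for } f\in\F.
\end{equation}

Let $\G$ be the closure of $d\F$ in the space of $L^2$ forms. The Riesz transform $\Rz$ is the partial isometry from $(\ker A)^\perp$ onto $\G$ such that $d=\Rz A$. We have $\Rz^*df=Af$ for $f\in\F$, and the spectral theorem gives
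\begin{equation}\label{limit}
d(A+\eta)^{-1}h\longrightarrow\Rz h\quad\text{in $L^2$ as $\eta\to0$,}\qquad\text{for } h\in L^2.
\end{equation}
By \eqref{resolvent}, \eqref{limit} and Fatou's lemma, \eqref{Rp} is equivalent to $\|\Rz h\|_p\lesssim\|h\|_p$ for $h\in L^2\cap L^p$. On a smooth manifold, it is also equivalent to the same inequality for test functions $f$, since these form a core in $L^p$ \cite{Str83}. From $Af=\Rz^*df$, we see that \eqref{Rp} implies (RR$_{p'}$).

We say that $\Rz$ is of \emph{restricted weak type} $(p,p)$ if $\|\Rz h\|_{L^{p,\infty}}\lesssim m(F)^{1/p}$ whenever $|h|\le\1_F$ and $m(F)<\infty$. If $p>2$, this implies (R$_r$) for $2\le r<p$, by the Stein--Weiss interpolation theorem \cite[Chapter V, Theorem 3.15]{SW71}.

The space $\D$ consists of the functions $u$ (in $W^{1,2}_{loc}$ on a manifold) with $du\in\G$. Every element of $\G$ is of this form, by connectedness and the Poincar\'e inequality on small balls. For an open set $U$, let $\G_U$ be the closure of the differentials of the test functions supported in $U$. A function $u\in\D$ is harmonic in $U$ if and only if $du\perp\G_U$.

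Two structures on the same set are \emph{$\Lambda$-bi-Lipschitz equivalent} if $\Lambda^{-1}m\le m'\le\Lambda m$ and $\Lambda^{-1}\nabla f\le\nabla'f\le\Lambda\nabla f$ for all $f$. A map $\phi:\Gamma\to\Gamma'$ is a \emph{rough isometry} if, for some $\Lambda$, every point of $\Gamma'$ is within distance $\Lambda$ of $\phi(\Gamma)$ and
\[
\Lambda^{-1}\dist(x,y)-\Lambda\le\dist(\phi(x),\phi(y))\le\Lambda\dist(x,y)+\Lambda.
\]
There is then a rough isometry $\psi:\Gamma'\to\Gamma$ such that $\psi\circ\phi$ and $\phi\circ\psi$ are at bounded distance from the identity.

\section{Basic tools}

The first lemma is our substitute for off-diagonal estimates. The semigroup inequality in its proof also appears in \cite[(5.2)]{BS26}.

\begin{lemma}\label{lemL1}
If $b\in\F$ and $m(\{b\ne0\})\le s<\infty$, then $\|Ab\|_1\le2s^{1/2}\|\nabla b\|_2$.
\end{lemma}

\begin{proof}
Let $U=\{b\neq0\}$. Then $b\in L^1$. Since $e^{-tA}$ is a contraction on $L^1$,
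\[
\int_{\Gamma\setminus U}|e^{-tA}b|\,dm\le\int_U\big(|b|-|e^{-tA}b|\big)\,dm\le\int_U|b-e^{-tA}b|\,dm.
\]
Hence
\[
\|b-e^{-tA}b\|_1\le2\int_U|b-e^{-tA}b|\,dm\le2s^{1/2}\,t\,\|Ab\|_2.
\]
We divide by $t$ and let $t\to0$, using Fatou's lemma.
\end{proof}

The penalization in the next proof is the one of \cite[Theorem 1.3]{CJLL26}. What we add is that $U$ depends neither on $\theta$ nor on $\eta$.

\begin{lemma}\label{lemSweep}
Let $0\le w\in L^1\cap L^2$ and $\lambda>0$. There exists a set $U$ with $m(U)\le\|w\|_1/\lambda$ and the following property. For all $\eta>0$ and $\theta\in L^\infty$, we can write
\[
\theta w=(A+\eta)b+\nu,
\]
where $b\in\F$ vanishes a.e.\ outside $U$ and
\begin{equation}\label{nubound}
\|\nu\|_r^r\le\lambda^{r-1}\int_\Gamma|\theta|^rw\,dm\qquad\text{for all } r\in[1,\infty).
\end{equation}
\end{lemma}

\begin{proof}
\noindent{\bf Step 1: The penalized equation.} For $\eta>0$ and $k\ge1$, the map
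\[
\Psi_{k,\eta}(v)=(A+\eta+k)^{-1}\big(w+(kv-\lambda)^+\big)
\]
is an order preserving strict contraction of $L^2$, with non-negative values. Its fixed point $u=u_{k,\eta}\in\F$ is non-negative and solves
\[
(A+\eta)u+\min(ku,\lambda)=w.
\]
If $k'\ge k$ and $\eta'\ge\eta$, then $(A+\eta')u+\min(k'u,\lambda)\ge w$, and so $\Psi_{k',\eta'}(u)\le u$. By iteration, $u_{k',\eta'}\le u_{k,\eta}$.

\medskip

\noindent{\bf Step 2: Linearization.} Put $V=\min(k,\lambda/u)$, with $V=k$ on $\{u=0\}$, and
\[
S:=(A+\eta+V)^{-1}=\sum_{n\ge0}\big[(A+\eta+k)^{-1}(k-V)\big]^n(A+\eta+k)^{-1}.
\]
The series converges as an operator on $L^1$ and on $L^2$, and $S$ is positive. Moreover $Sw=u$ and $Vu=\min(ku,\lambda)$.

If $0\le h\in L^1\cap L^2$ and $v=Sh$, then $v=(A+\eta+k)^{-1}(h+(k-V)v)$. Integrating, we get $(\eta+k)\int v\le\int h+\int(k-V)v$, and therefore
\begin{equation}\label{mass}
\int_\Gamma V\,Sh\,dm\le\int_\Gamma h\,dm.
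\end{equation}
Set $b_k=S(\theta w)$ and $\nu_k=Vb_k$. Then $\theta w=(A+\eta)b_k+\nu_k$ and $|b_k|\le\|\theta\|_\infty u_{k,\eta}$. The linear map $\theta\mapsto VS(\theta w)$ is positive and sends $1$ to $Vu\le\lambda$. H\"older's inequality thus gives $|\nu_k|^r\le\lambda^{r-1}VS(|\theta|^rw)$. By \eqref{mass}, $\nu_k$ satisfies \eqref{nubound}.

\medskip

\noindent{\bf Step 3: The limit.} Let $u_\eta$ be the decreasing limit of $u_{k,\eta}$ as $k\to\infty$, and let $U_\eta=\{u_\eta>0\}$. On $U_\eta$, we have $\min(ku_{k,\eta},\lambda)\to\lambda$. So \eqref{mass} with $h=w$ and Fatou's lemma give $\lambda m(U_\eta)\le\|w\|_1$. By Step 1, the sets $U_\eta$ increase as $\eta$ decreases. Hence $U:=\bigcup_nU_{1/n}$ contains all of them, and $m(U)\le\|w\|_1/\lambda$.

Along a subsequence, $\nu_k$ converges weakly in $L^2$ to a function $\nu$, which still satisfies \eqref{nubound}. Then $b_k$ converges weakly to $b:=(A+\eta)^{-1}(\theta w-\nu)\in\F$, and $|b|\le\|\theta\|_\infty u_\eta$. So $b$ vanishes outside $U$.
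\end{proof}

We recall the theorem of \cite{CJLL26}, with its short proof, in the form that we need.

\begin{proposition}\label{prCD}
The bound \eqref{Rp} holds for $1<p\le2$, and \eqref{RRp} holds for $2\le p<\infty$. The constants depend only on $p$ and $\kappa$.
\end{proposition}

\begin{proof}
Let $h\in L^1\cap L^2$ and $\lambda>0$. Apply Lemma~\ref{lemSweep} with $w=|h|$ and $\theta=\sgn h$. Then $d(A+\eta)^{-1}h=db+d(A+\eta)^{-1}\nu$, and \eqref{local} gives
\[
m(\{|d(A+\eta)^{-1}h|>\lambda\})\le\kappa\,m(U)+\lambda^{-2}\|\nu\|_2^2\le(\kappa+1)\frac{\|h\|_1}{\lambda}.
\]
By \eqref{limit}, $\Rz$ is of weak type $(1,1)$. We conclude by interpolation and duality.
\end{proof}

\begin{lemma}\label{lemTrunc}
Let $1\le p<q<\infty$ and $\eta,s>0$. For every $f\in\F$ such that $(A+\eta)f\in L^p$, there exists $g\in\F$ with
\[
m(\{f\ne g\})\le s\qquad\text{and}\qquad\|(A+\eta)g\|_q\le2s^{\frac1q-\frac1p}\|(A+\eta)f\|_p.
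\]
\end{lemma}

\begin{proof}
Let $h=(A+\eta)f$, which we may assume to be non-zero. Put $\lambda=s^{-1/p}\|h\|_p$ and $w=|h|\1_{\{|h|>\lambda\}}$, so that $\|w\|_1\le\lambda^{1-p}\|h\|_p^p=\lambda s$. Apply Lemma~\ref{lemSweep} with $\theta=\sgn h$ and set $g=f-b$. Then $m(\{f\ne g\})\le s$ and
\[
(A+\eta)g=h\1_{\{|h|\le\lambda\}}+\nu.
\]
Each of the two terms has $L^q$ norm at most $\lambda s^{1/q}$.
\end{proof}

\section{Proof of Theorems \ref{ThMain} and \ref{ThOpen}}

\subsection{The Lusin property is necessary}

\begin{proof}[Proof of Theorem~\ref{ThOpen} i]
The bound \eqref{Rp} follows by interpolation between (R$_2$) and (R$_q$).

Let $f\in\F$ and $s>0$. We may assume that $0<\|\nabla f\|_p<\infty$. Choose $M$ such that $m(\{|f|>M\})\le s/2$, and put $f_1=\max(-M,\min(f,M))$. Then $f_1\in\F\cap L^p$ and $\nabla f_1\le\nabla f$. By Proposition~\ref{prCD}, we have $\|(A+\eta)f_1\|_p\lesssim\|\nabla f\|_p$ if $\eta$ is small enough.

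Let $g$ be given by Lemma~\ref{lemTrunc} for $f_1$ and $s/2$. Then $m(\{f\ne g\})\le s$, and (R$_q$) and \eqref{resolvent} yield
\[
\|\nabla g\|_q\lesssim\|Ag\|_q\le2\|(A+\eta)g\|_q\lesssim s^{\frac1q-\frac1p}\|\nabla f\|_p.\qedhere
\]
\end{proof}

\subsection{The Lusin property is sufficient}

We start with an elementary fact on functions that live at different scales.

\begin{lemma}\label{lemLac}
Let $1<p<q<\infty$, $s>0$, and $t_i=2^{-i}s$ for $i\in\Z$. If
\[
\|h_i\|_1\le t_i^{1-\frac1p}\qquad\text{and}\qquad\|h_i\|_q\le t_i^{\frac1q-\frac1p}\qquad\text{for } 1\le i\le N,
\]
then $\|h_1+\dots+h_N\|_p\le C_{p,q}N^{1/p}$.
\end{lemma}

\begin{proof}
Let $H=\sum_ih_i$ and $\gamma=\min(1-\frac1p,\frac1p-\frac1q)$. For $j\in\Z$, we split the sum at $j$ and use Chebyshev's inequality:
\[
H^*(2t_j)\le t_j^{-1}\sum_{i>j}\|h_i\|_1+t_j^{-1/q}\sum_{i\le j}\|h_i\|_q\le t_j^{-1/p}\sum_{i=1}^N2^{-\gamma|i-j|}.
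\]
By Young's inequality on $\Z$,
\[
\|H\|_p^p\le\sum_j2t_jH^*(2t_j)^p\le2\sum_j\Big(\sum_{i=1}^N2^{-\gamma|i-j|}\Big)^p\lesssim N.\qedhere
\]
\end{proof}

In the rest of this subsection, we assume \eqref{Rp} and \eqref{Lpq}, where $2\le p<q<\infty$. For $a,s>0$, we say that $f\in\F$ is \emph{of size $a$ at scale $s$} if
\[
\|Af\|_p\le a\qquad\text{and}\qquad\|Af\|_q\le a\,s^{\frac1q-\frac1p}.
\]

\begin{proposition}\label{prStep}
There exist $\delta\in(0,1)$ and $C>0$ such that every $f$ of size $a$ at scale $s$ can be written $f=g+b$, where $b$ is of size $a/2$ at scale $\delta s$ and
\[
\|\nabla g\|_p\le Ca,\qquad\|\nabla g\|_q\le Ca\,s^{\frac1q-\frac1p}.
\]
\end{proposition}

\begin{proof}
\noindent{\bf Step 1: One truncation.} By \eqref{Rp}, $\|\nabla f\|_p\lesssim a$. For $i\ge1$, let $t_i=2^{-i}s$. By \eqref{Lpq}, we have $f=g_i+b_i$ with
\[
m(\{b_i\neq0\})\le t_i\qquad\text{and}\qquad\|\nabla g_i\|_q\lesssim a\,t_i^{\frac1q-\frac1p}.
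\]
The set $Z_i=\{\nabla b_i\ne0\}$ has measure at most $\kappa t_i$. Since $p,q\ge2$, H\"older's inequality gives
\[
\|\nabla b_i\|_2\le\|\nabla f\|_{L^2(Z_i)}+\|\nabla g_i\|_{L^2(Z_i)}\lesssim a\,t_i^{\frac12-\frac1p}.
\]
Therefore, by Lemma~\ref{lemL1},
\begin{equation}\label{bi1}
\|Ab_i\|_1\lesssim a\,t_i^{1-\frac1p}.
\end{equation}
On the other hand, (RR$_q$) holds by Proposition~\ref{prCD}. As $t_i\le s$ and $\frac1q-\frac1p<0$, we get
\begin{equation}\label{biq}
\|Ab_i\|_q\le\|Af\|_q+\|Ag_i\|_q\lesssim a\,t_i^{\frac1q-\frac1p}.
\end{equation}

\medskip

\noindent{\bf Step 2: Averaging.} Put
\[
g=\frac1N\sum_{i=1}^Ng_i\qquad\text{and}\qquad b=\frac1N\sum_{i=1}^Nb_i.
\]
By \eqref{bi1}, \eqref{biq} and Lemma~\ref{lemLac}, we have $\|Ab\|_p\le C_1N^{\frac1p-1}a$, with $C_1$ independent of $N$. We fix $N$ such that $C_1N^{\frac1p-1}\le\frac12$. With this choice,
\[
\|Ab\|_q+\|\nabla g\|_q\le C_2\,a\,s^{\frac1q-\frac1p}
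\]
for some constant $C_2$. We then fix $\delta$ so small that $C_2\le\frac12\delta^{\frac1q-\frac1p}$. Thus $b$ is of size $a/2$ at scale $\delta s$. Finally, $\|\nabla g\|_p\le\|\nabla f\|_p+\|\nabla b\|_p\lesssim a$ by \eqref{Rp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThOpen} ii]
Let $f$ be of size $a$ at scale $s$. Applying Proposition~\ref{prStep} repeatedly, we obtain for each $J$
\[
f=g^0+\dots+g^{J-1}+f_J,
\]
where $f_J$ is of size $2^{-J}a$ at scale $\delta^Js$ and
\[
\|\nabla g^n\|_p\lesssim2^{-n}a,\qquad\|\nabla g^n\|_q\lesssim2^{-n}a\,(\delta^ns)^{\frac1q-\frac1p}.
\]
By \eqref{Rp}, $\|\nabla f_J\|_p\to0$, and so $df=\sum_ndg^n$ in $L^p$.

Choose $r_0\in(p,q)$ close enough to $p$ to have $\delta^{\frac1{r_0}-\frac1p}<2$. By H\"older's inequality,
\begin{equation}\label{gain}
\|\nabla f\|_{r_0}\le\sum_{n\ge0}\|\nabla g^n\|_{r_0}\lesssim\sum_{n\ge0}2^{-n}a\,(\delta^ns)^{\frac1{r_0}-\frac1p}\lesssim a\,s^{\frac1{r_0}-\frac1p}.
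\end{equation}

Now let $|h|\le\1_F$ with $s=m(F)\in(0,\infty)$. By \eqref{resolvent}, the function $f=(A+\eta)^{-1}h$ is of size $2s^{1/p}$ at scale $s$, for every $\eta>0$. So \eqref{gain} and \eqref{limit} give $\|\Rz h\|_{r_0}\lesssim m(F)^{1/r_0}$. In particular $\Rz$ is of restricted weak type $(r_0,r_0)$, and (R$_r$) holds for all $r\in(p,r_0)$. All the constants above depend only on the data listed in the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThMain}]
The equivalence of \textit{i.} and \textit{iii.} is Theorem~\ref{ThOpen} with $p=2$, and \textit{ii.} obviously implies \textit{i}. Assume that (R$_r$) holds for some $r>2$. By Proposition~\ref{prCD} and interpolation, \eqref{Rp} holds for $1<p\le r$. By duality, \eqref{RRp} holds for $r'\le p<\infty$. This gives \textit{ii}.
\end{proof}

\section{Proof of Theorem \ref{ThQI}}

By Theorem~\ref{ThMain}, we only have to prove the invariance of \eqref{Lpq}. In case (a) it is immediate from the definition, and the constant is changed by a factor that depends only on $\Lambda$. We turn to case (b), and we assume that $\Gamma'$ satisfies \eqref{Lpq}.

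\subsection{Preliminary facts}

On a space of bounded geometry, for each $R\ge1$ and $r\in[1,\infty)$, the balls $B$ with radius in $[\frac12,R]$ satisfy
\begin{equation}\label{locP}
m(B)\approx1\qquad\text{and}\qquad\|f-f_B\|_{L^r(B)}\lesssim\|\nabla f\|_{L^r(2B)}.
\end{equation}
This is clear on graphs. On manifolds, it follows from the Bishop--Gromov and Buser inequalities \cite[Section 5.6]{Sal02}.

\begin{lemma}\label{lemLoc}
Let $\Gamma$ have bounded geometry and let $2\le p<q<\infty$. For all $e\in\F$ and $s>0$, there exists $g\in\F$ with
\[
m(\{e\ne g\})\le s\qquad\text{and}\qquad\|\nabla g\|_q\lesssim s^{\frac1q-\frac1p}\big(\|e\|_p+\|\nabla e\|_p\big).
\]
\end{lemma}

\begin{proof}
The operator $d(A+1)^{-1}$ is bounded on $L^q$. On graphs, this is because $d$ is bounded. On manifolds with Ricci curvature bounded below, it is Bakry's theorem \cite[Theorem 4.1 and Lemma 4.2]{Bak87}. Moreover $\|(A+1)e\|_p\lesssim\|e\|_p+\|\nabla e\|_p$ by Proposition~\ref{prCD}. It remains to apply Lemma~\ref{lemTrunc} with $\eta=1$.
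\end{proof}

We use the transfer operators of \cite{Kan85,CSC95}. Let $(x_i)$ be a maximal $1$-separated family in $\Gamma$. Let $(\chi_i)$ be a partition of unity such that $\chi_i\ge0$ is supported in $B(x_i,2)$ and $\nabla\chi_i\lesssim1$. Put $B_i'=B(\phi(x_i),1)\subset\Gamma'$ and, for a function $F$ on $\Gamma'$,
\[
T'F=\sum_iF_{B_i'}\,\chi_i.
\]
Exchanging the roles of $(\Gamma,\phi)$ and $(\Gamma',\psi)$, we define in the same way an operator $T$ from functions on $\Gamma$ to functions on $\Gamma'$.

For each $R$, the balls $B(x_i,R)$ have bounded overlap, and so do the balls $B(\phi(x_i),R)$. Hence, for $1\le r<\infty$ and any sequence $(c_i)$,
\begin{equation}\label{seq}
\Big\|\sum_ic_i\chi_i\Big\|_r+\Big\|\nabla\sum_ic_i\chi_i\Big\|_r\lesssim\Big(\sum_i|c_i|^r\Big)^{1/r}.
\end{equation}
In particular, $T$ and $T'$ map $L^2$ into the corresponding space $\F$. Furthermore,
\begin{equation}\label{transfer}
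\|\nabla Tf\|_r\lesssim\|\nabla f\|_r,\qquad\|\nabla T'F\|_r\lesssim\|\nabla F\|_r,\qquad\|f-T'Tf\|_r\lesssim\|\nabla f\|_r.
\end{equation}
Indeed, near $x_i$ we have $dT'F=\sum_j(F_{B_j'}-F_{B_i'})\,d\chi_j$, where only the $x_j$ at bounded distance from $x_i$ contribute. By \eqref{locP}, these differences are controlled by $\|\nabla F\|_{L^r(B(\phi(x_i),R))}$ for some fixed $R$. The same argument applies to $T$. Finally, near $x_i$, the function $T'Tf$ is a convex combination of averages of $f$ over unit balls at bounded distance from $x_i$, and we use \eqref{locP} again.

\subsection{Transfer of the Lusin property}

Let $f\in\F$ be a function on $\Gamma$ with $\|\nabla f\|_p=1$, and let $s>0$. We apply \eqref{Lpq} on $\Gamma'$ to $F=Tf$. This gives $F=G+b$, with
\[
m'(\{b\ne0\})\le s\qquad\text{and}\qquad\|\nabla G\|_q\lesssim s^{\frac1q-\frac1p}.
\]
By \eqref{local} and H\"older's inequality, $\|\nabla b\|_p\lesssim1$.

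Let $I$ be the set of the indices $i$ such that $b\neq0$ on more than half of the measure of $B'_i$. Then $\#I\lesssim s$. For $i\notin I$, \eqref{locP} gives $|b_{B_i'}|\lesssim\|\nabla b\|_{L^p(2B_i')}$. Write $T'b=b_1+b_2$, where $b_1$ is the sum over $i\in I$ and $b_2$ is the sum over $i\notin I$. By \eqref{seq}, both belong to $\F$, and
\[
m(\{b_1\neq0\})\lesssim s,\qquad\|b_2\|_p+\|\nabla b_2\|_p\lesssim1.
\]
We now have
\[
f=T'G+b_1+e,\qquad\text{where } e=f-T'Tf+b_2.
\]
By \eqref{transfer}, $\|e\|_p+\|\nabla e\|_p\lesssim1$. Let $g_1$ be the approximation of $e$ given by Lemma~\ref{lemLoc}, and put $g=T'G+g_1$. Then
\[
m(\{f\ne g\})\lesssim s\qquad\text{and}\qquad\|\nabla g\|_q\lesssim s^{\frac1q-\frac1p}.
\]
After dividing $s$ by a constant, this is \eqref{Lpq} on $\Gamma$. Theorem~\ref{ThQI} follows. \qed

\section{Proof of Theorem \ref{ThH}}

Let $p\in(2,\infty)$ and $\alpha=\frac12-\frac1p\in(0,\frac12)$. Since $p>2$, the $L^{p,\infty}$ norm of a form $\omega$ is comparable to $\sup_Em(E)^{-\alpha}\|\omega\|_{L^2(E)}$. So $\Rz$ is of restricted weak type $(p,p)$ if and only if, for all sets $E$ and $F$ of finite measure,
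\begin{equation}\label{RW}
\|\Rz h\|_{L^2(E)}\lesssim m(E)^\alpha\,m(F)^{1/p}\qquad\text{whenever } |h|\le\1_F.
\end{equation}
We prove that \eqref{RW} and \eqref{Hp} are equivalent. The other assertions of the theorem then follow by interpolation.

\subsection{From harmonic functions to the Riesz transform}

Assume \eqref{Hp}, and let $E$, $F$, $h$ be as in \eqref{RW}. For $j\ge0$, let $U_j$ be the union of the sets given by \eqref{Hp} for $K=1,2,\dots,2^j$. The sets $U_j$ increase, and $m(U_j)\le2^{j+1}m(E)$. Moreover,
\begin{equation}\label{decay}
\|\omega\|_{L^2(E)}\lesssim2^{-j\alpha}\|\omega\|_2\qquad\text{for all $\omega\in\G$ orthogonal to $\G_{U_j}$.}
\end{equation}

Let $P_j$ be the orthogonal projection onto $\G_{U_j}$ and let $\omega=\Rz h$. If $\varphi$ is a test function supported in $U_j$, Lemma~\ref{lemL1} gives
\[
|\langle\omega,d\varphi\rangle|=|\langle h,A\varphi\rangle|\le\|A\varphi\|_1\le2m(U_j)^{1/2}\|\nabla\varphi\|_2.
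\]
Since we also have $\|\omega\|_2\le m(F)^{1/2}$, we obtain
\[
\|P_j\omega\|_2\lesssim\min\big(m(F),2^jm(E)\big)^{1/2}.
\]
We write
\[
\omega=P_0\omega+\sum_{j=0}^{J-1}(P_{j+1}-P_j)\omega+(I-P_J)\omega,
\]
apply \eqref{decay} to all the terms but the first, and let $J\to\infty$. As $0<\alpha<\frac12$, we get
\[
\|\omega\|_{L^2(E)}\lesssim\sum_{j\ge0}2^{-j\alpha}\min\big(m(F),2^jm(E)\big)^{1/2}\lesssim m(E)^\alpha m(F)^{\frac12-\alpha}.
\]
This is \eqref{RW}.

\subsection{From the Riesz transform to harmonic functions}

The difficulty is to find a single set $U$ that works for all harmonic functions. We use the following variant of the Nikishin--Maurey factorization theorem \cite{Mau74}.

\begin{lemma}\label{lemFact}
Let $\mathcal H$ be a Hilbert space and let $T:\mathcal H\to L^2(\Gamma)$ be bounded and linear. Assume that
\[
\int_S|T\xi|\,dm\le m(S)^{1/p}\|\xi\|
\]
for all $\xi\in\mathcal H$ and all sets $S$. Then for every $t>0$ there is a set $S$ with $m(S)\le t$ such that
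\[
\|T\xi\|_{L^2(\Gamma\setminus S)}\le C_p\,t^{-\alpha}\|\xi\|\qquad\text{for all }\xi\in\mathcal H.
\]
\end{lemma}

\begin{proof}
The set $\mathcal K=\{\zeta\in L^\infty:0\le\zeta\le1,\ \int\zeta\,dm\le t/2\}$ is convex and weak-$*$ compact.

Take $\xi_1,\dots,\xi_n\in\mathcal H$ with $\sum_i\|\xi_i\|^2=1$, and let $G=(\sum_i|T\xi_i|^2)^{1/2}$. If the $X_i$ are independent standard Gaussian variables, then $G=\sqrt{\pi/2}\;\mathbb E|T\sum_iX_i\xi_i|$. So $\int_SG\,dm\le2m(S)^{1/p}$ for all $S$, and $m(\{G>y\})\le(2/y)^{p'}$ for all $y>0$. Choose $y$ such that $(2/y)^{p'}=t/2$. Then $\zeta=\1_{\{G>y\}}$ belongs to $\mathcal K$ and, since $p'<2$,
\[
\int_\Gamma(1-\zeta)G^2\,dm\le\int_0^y2z\,(2/z)^{p'}\,dz=c_p\,t^{-2\alpha}.
\]

Consider the functions
\[
\zeta\longmapsto\sum_i\Big(\int_\Gamma(1-\zeta)|T\xi_i|^2\,dm-c_pt^{-2\alpha}\|\xi_i\|^2\Big),
\]
where $(\xi_i)$ is any finite family. They are affine and weak-$*$ continuous on $\mathcal K$, and they form a convex cone. We have just seen that each of them is non-positive somewhere. By Ky Fan's minimax lemma \cite[9.10]{DJT95}, they are all non-positive at a common $\zeta\in\mathcal K$. The set $S=\{\zeta>\frac12\}$ has the required properties.
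\end{proof}

Assume \eqref{RW}. Fix $E$ and $K$, and put $s=Km(E)$.

\medskip

\noindent{\bf Step 1: Factorization.} Let $\mathcal H$ be the space of the $L^2$ forms that vanish outside $E$. For $\xi\in\mathcal H$ and a set $S$ of finite measure, \eqref{RW} applied to $h=\1_S\sgn(\Rz^*\xi)$ gives
\[
\int_S|\Rz^*\xi|\,dm=\langle\Rz h,\xi\rangle\lesssim m(E)^\alpha m(S)^{1/p}\|\xi\|_2.
\]
For $j\ge0$, let $S_j$ be the union of the sets given by Lemma~\ref{lemFact} for $t=2^{-i}s$, $i\ge j$. The sets $S_j$ decrease, $m(S_j)\le2^{1-j}s$, and
\begin{equation}\label{Sj}
\|\Rz^*\xi\|_{L^2(\Gamma\setminus S_j)}\lesssim2^{j\alpha}K^{-\alpha}\|\xi\|_2\qquad\text{for }\xi\in\mathcal H.
\end{equation}

\medskip

\noindent{\bf Step 2: Construction of $U$.} Fix $\gamma\in(2\alpha,1)$. Let $W_j$ be the set given by Lemma~\ref{lemSweep} for $w=\1_{S_j}$ and $\lambda=2^{-\gamma j}$, and let $W=\bigcup_jW_j$. Then
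\[
m(W)\le\sum_{j\ge0}2^{\gamma j}2^{1-j}s\lesssim s.
\]
We claim that there is an open set $U$, with $m(U)\le m(W)+s$, such that $db\in\G_U$ for every $b\in\F$ that vanishes a.e.\ outside $W$.

On a graph we take $U=W$. On a manifold, these functions $b$ form a closed subspace of the separable space $\F$. Pick a dense sequence $(b_n)$ in this subspace, with quasi-continuous representatives. The set $\bigcup_n\{b_n\neq0\}$ has measure at most $m(W)$, so it is contained in an open set $U$ with $m(U)\le m(W)+s$. A quasi-continuous function of $\F$ that vanishes outside $U$ is a limit in $\F$ of test functions supported in $U$ \cite[Lemma 2.3.4]{FOT11}. The claim follows.

\medskip

\noindent{\bf Step 3: A mean value inequality.} Let $u\in\D$ be harmonic in $U$ and put $v=\Rz^*du$. Then $v\perp\ker A$, $\Rz v=du$ and $\|v\|_2=\|\nabla u\|_2$. We claim that
\begin{equation}\label{mean}
\|v\|_{L^2(S_j)}\le2^{-\gamma j/2}\|v\|_2.
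\end{equation}
Let $\theta\in L^\infty$ and $\eta>0$. By Lemma~\ref{lemSweep}, we have $\theta\1_{S_j}=(A+\eta)b+\nu$, where $b$ vanishes outside $W$ and $\|\nu\|_2\le2^{-\gamma j/2}\|\theta\|_{L^2(S_j)}$. By Step 2, $\langle v,Ab\rangle=\langle du,db\rangle=0$. Therefore
\[
\langle v,\theta\1_{S_j}\rangle=\langle v,\nu\rangle+\eta\langle v,b\rangle=\langle v,\nu\rangle+\big\langle\eta(A+\eta)^{-1}v,\ \theta\1_{S_j}-\nu\big\rangle.
\]
The last term tends to $0$ with $\eta$, because $v\perp\ker A$ and $\nu$ stays bounded in $L^2$. Taking the supremum over $\theta$, we obtain \eqref{mean}.

\medskip

\noindent{\bf Step 4: Conclusion.} For $\xi\in\mathcal H$, we have $\langle du,\xi\rangle=\langle v,\Rz^*\xi\rangle$. Up to a null set, $\Gamma$ is the disjoint union of $\Gamma\setminus S_0$ and of the sets $S_j\setminus S_{j+1}$. By \eqref{Sj} and \eqref{mean},
\[
|\langle du,\xi\rangle|\lesssim K^{-\alpha}\|v\|_2\|\xi\|_2\Big(1+\sum_{j\ge0}2^{-\gamma j/2}2^{j\alpha}\Big)\lesssim K^{-\alpha}\|\nabla u\|_2\|\xi\|_2.
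\]
Thus $\|\nabla u\|_{L^2(E)}^2\lesssim K^{\frac2p-1}\|\nabla u\|_2^2$, while $m(U)\le C_0Km(E)$ for some constant $C_0$. To get \eqref{Hp}, we replace $K$ by $K/C_0$ when $K\ge C_0$, and we take $U=\emptyset$ otherwise. \qed

\section{Proof of Corollary \ref{Cor}}

\begin{lemma}\label{lemHaj}
Let $p\ge2$. Assume that every $f\in\F$ satisfies \eqref{Haj} for some $G$ with $\|G\|_{L^{p,\infty}}\lesssim\|\nabla f\|_p$. Then \eqref{Lpq} holds for all $q\in(p,\infty)$.
\end{lemma}

\begin{proof}
Let $\|\nabla f\|_p=1$ and $s>0$. Choose $\lambda\approx s^{-1/p}$ and $M$ so that the set $X=\{G\le\lambda,\ |f|\le M\}$ has a complement of measure at most $s$. After removing a null set from $X$, the restriction of $f$ to $X$ is $2\lambda$-Lipschitz. We extend it to a $2\lambda$-Lipschitz function $g$ on $\Gamma$ with $|g|\le M$.

We have $g=f$ on $X$, and $dg=df$ outside a set of measure at most $\kappa s$. So $g\in\F$ and $\|\nabla g\|_p\lesssim1$. Finally,
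\[
\|\nabla g\|_q\le\|\nabla g\|_p^{p/q}\,\|\nabla g\|_\infty^{1-p/q}\lesssim s^{\frac1q-\frac1p}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of i]
Combine Lemma~\ref{lemHaj} and Theorem~\ref{ThMain}.
\end{proof}

\begin{proof}[Proof of ii]
It suffices to prove that one Cayley graph of $\Z_2\wr\Z$ satisfies \eqref{Lpq} for all $2\le p<q<\infty$. Indeed, so does $\Gamma$ by Theorem~\ref{ThQI}. Theorem~\ref{ThOpen} then shows that the interval $\{p\ge2:\text{\eqref{Rp} holds}\}$ has no largest element, and Proposition~\ref{prCD} covers $p<2$.

We use the following Cayley graph. Its vertices are the pairs $(\sigma,j)$, where $j\in\Z$ and $\sigma$ is a finitely supported configuration of lamps placed on the edges of $\Z$. The vertices $(\sigma,j)$ and $(\sigma',j+1)$ are neighbors if $\sigma=\sigma'$ except possibly on the edge $\{j,j+1\}$.

For $a\le b$, let $E_{a,b}$ be the operator that averages over the lamps between $a$ and $b$, and put
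\[
M_1\varphi(\sigma,k)=\sup_{a\le k\le b}E_{a,b}|\varphi|(\sigma,k).
\]
For fixed $k$, we have $E_{a,b}=E_{a,k}E_{k,b}$, and each factor runs through a monotone sequence of conditional expectations. By Doob's inequality, $M_1$ is bounded on $L^p$. The uncentered Hardy--Littlewood maximal operator $M_2$ in the variable $j$ is also bounded on $L^p$.

Let $a\le j\le b$. Starting from $(\sigma,j)$, walk left to $a$ and then right to $b$, resampling uniformly each lamp that is crossed. Whenever the walker is at $k$, the lamps of some interval containing $k$ are uniformly distributed, and the other lamps agree with $\sigma$. The expected value of $\nabla f$ at that moment is thus at most $M_1(\nabla f)(\sigma,k)$. Each $k$ is visited at most twice, so
\[
|f(\sigma,j)-E_{a,b}f(\sigma,b)|\lesssim\sum_{k=a}^bM_1(\nabla f)(\sigma,k)\le(b-a+1)\,M_2M_1(\nabla f)(\sigma,j).
\]

If $(\sigma,j)$ and $(\sigma',j')$ are at distance $n\ge1$, take $a=j-n$ and $b=j+n$. Then $j'\in[a,b]$ and $E_{a,b}f(\sigma,b)=E_{a,b}f(\sigma',b)$. Hence \eqref{Haj} holds with $G=CM_2M_1(\nabla f)$, and Lemma~\ref{lemHaj} applies.
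\end{proof}

\begin{proof}[Proof of iii]
On a manifold with non-negative Bakry--\'Emery Ricci curvature, (R$_4$) holds with an absolute constant \cite{Bak87}. So does (L$_{2,4}$), by Theorem~\ref{ThOpen}~\textit{i}. Therefore $\Gamma$ satisfies (L$_{2,4}$) with a constant that depends only on $\Lambda$. We conclude by Theorem~\ref{ThOpen}~\textit{ii.} and interpolation with (R$_2$).
\end{proof}

\begin{proof}[Proof of iv]
We check \eqref{Hp}. Let $K\ge2$ and $U=\{M\1_E>1/K\}$, where $M$ is the uncentered maximal operator. The set $U$ is open, it contains $E$ up to a null set, and $m(U)\lesssim Km(E)$. Also $U\neq\Gamma$, because a non-compact doubling manifold has infinite measure.

Let $(B_i)$ be a Whitney covering of $U$. Thus $3B_i\subset U$, the balls $2B_i$ have bounded overlap, and a fixed dilate of each $B_i$ meets $\Gamma\setminus U$. The last property gives $m(E\cap B_i)\lesssim m(B_i)/K$. If $u\in\D$ is harmonic in $U$, then H\"older's inequality and \eqref{RH} yield
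\[
\int_E|\nabla u|^2\,dm\le\sum_im(E\cap B_i)^{1-\frac2p}\|\nabla u\|_{L^p(B_i)}^2\lesssim K^{\frac2p-1}\sum_i\int_{2B_i}|\nabla u|^2\,dm.
\]
By bounded overlap, and after dividing $K$ by a constant, this is \eqref{Hp}. Theorem~\ref{ThH} concludes.
\end{proof}

\end{document}
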